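\documentclass[12pt]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\setlist[enumerate]{label=(\alph*)}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\orb}{\mathrm{orb}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\SU}{SU}
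\DeclareMathOperator{\Sym}{Sym}

\title{Measurable structures and amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A structure is \defn{measurable}, in the sense of Macpherson and Steinhorn, if its definable sets carry a dimension and a measure like those found in pseudofinite fields. Elwes and Macpherson asked whether any of Hrushovski's $\omega$-categorical constructions is measurable. Evans and Marimon have ruled out certain families. We show that the answer is no in general. This follows from our main theorem: the automorphism group of every $\omega$-categorical measurable structure is amenable. The proof is phrased in terms of the pre-Galois category of the group, and lowers dimension by passing to a randomly chosen slice of this category.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

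By a theorem of Chatzidakis, van den Dries, and Macintyre \cite{CDM}, a set defined by a fixed formula over a large finite field of order $q$ has roughly $\mu q^d$ points, where $(d,\mu)$ is taken from a finite list. Macpherson and Steinhorn \cite{MS} turned the formal properties of $d$ and $\mu$ into axioms, and called a structure \defn{measurable} if it satisfies them (see Definition~\ref{defn:meas}). Measurable structures are supersimple of finite rank.

Many measurable structures are $\omega$-categorical. Examples include vector spaces over finite fields, the smoothly approximable structures of \cite{CH}, and the Rado graph. All known examples are one-based, which means, roughly, that their geometry is no more complicated than linear algebra. On the other hand, Hrushovski \cite{Hrushovski} used predimensions to build $\omega$-categorical supersimple structures of finite rank that are not one-based. This led Elwes and Macpherson \cite{EM} to two questions:
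\begin{enumerate}
\item Is every $\omega$-categorical measurable structure one-based?
\item Is any of Hrushovski's $\omega$-categorical structures measurable?
\end{enumerate}
In this paper, we answer (b). We do not settle (a), but we find a strong restriction on any counterexample.

\subsection{The main theorem}

A topological group is \defn{amenable} if each of its continuous actions on a non-empty compact Hausdorff space preserves a Radon probability measure. We give $\Aut(M)$ the topology of pointwise convergence.

\begin{theorem} \label{mainthm}
If $M$ is a countable $\omega$-categorical measurable structure then $\Aut(M)$ is amenable.
\end{theorem}

The hypothesis concerns only the definable sets, whereas the conclusion allows one to average arbitrary additional structure on $M$. This is what makes the theorem useful.

Say that a relation $R \subset X^r$ is \defn{sparse} if there is a constant $c$ such that $\vert R \cap A^r \vert \le c \vert A \vert$ for all finite $A \subset X$.

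\begin{theorem} \label{mainthm2}
Let $R \subset X^r$ be a non-empty sparse relation that is interpretable, with parameters, in an $\omega$-categorical measurable structure. Then one of the $r$ projections $R \to X$ has a finite non-empty fiber.
\end{theorem}

Hrushovski's structures are sparse by design, and so we obtain the answer to (b). The precise class of structures is described in \S \ref{ss:hrush}.

\begin{corollary} \label{maincor}
No $\omega$-categorical Hrushovski construction is measurable. In fact, none is interpretable in an $\omega$-categorical measurable structure.
\end{corollary}

\subsection{Previous work}

Two cases of question (b) were known. Evans \cite{Evans2} deduced a higher amalgamation property of measurable structures from hypergraph removal, and found Hrushovski constructions that violate it. Marimon \cite{Marimon1,Marimon2} treated a family of graphs, which may satisfy higher amalgamation, by showing that certain equations satisfied by the measures of small configurations have no positive solution. Both arguments depend on which small configurations the construction permits. Ours makes no assumption on the arity, the weights, or the control function.

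The link between sparseness and amenability is due to Evans, Hubi\v{c}ka, and Ne\v{s}et\v{r}il \cite{EHN}. They showed that the space of orientations of a sparse graph can obstruct amenability, and we use their argument to deduce Theorem~\ref{mainthm2}. The new ingredient is Theorem~\ref{mainthm}.

\subsection{Overview of proof}

Put $G=\Aut(M)$. We phrase the proof in terms of the pre-Galois category $\bS(G)$ of Harman and Snowden \cite{HS}. From this perspective $M$ is just one object among many, quotient objects are always available, a product of atoms is described by a finite set of amalgamations, and naming a parameter amounts to passing to a slice category.

Both sides of Theorem~\ref{mainthm} can be expressed in these terms. A measure gives a probability distribution on each set of amalgamations. Amenability follows if every finite diagram of atoms carries discrete probability measures that are almost compatible with the arrows.

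We produce such measures by induction on the largest dimension in the diagram. Each point $e$ of an atom has a \defn{socle} $\sigma(e)$, which is the part of $e$ controlled by sets of rank one. We adjoin to $\sigma(e)$ a large random supply of generic elements, and remember only the algebraic closure $z$ of the result. The dimension of $e$ over $z$ is smaller than that of $e$, so the inductive hypothesis applies in the slice over $z$.

The main point is that this procedure almost commutes with a map $e \mapsto a$ of atoms. After adding one generic element to $\sigma(e)$ and another to $\sigma(a)$, the two have the same algebraic closure, and one extra element cannot be detected in a large Poisson sample.

\subsection{Outline}

In \S \ref{s:meas}, we recall the category $\bS(G)$ and the basic facts about measurable structures. In \S \ref{s:socle}, we study socles. In \S \ref{s:laws}, we construct the random slice. In \S \ref{s:amen}, we prove Theorem~\ref{mainthm}. The applications are given in \S \ref{s:sparse}.

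\subsection{Notation}

The following symbols are used throughout:
\begin{description}[align=right,labelwidth=2.5cm,leftmargin=!]
\item[ $G_a$ ] the stabilizer of $a$ in $G$
\item[ $X^{\orb}$ ] the set of $G$-orbits on $X$
\item[ $a \perp_c b$ ] $a$ and $b$ are independent over $c$ (see \S \ref{ss:indep})
\item[ $\sigma(a)$ ] the socle of $a$ (see \S \ref{ss:socle})
\item[ $\Sym(Y)$ ] the set of finite multisets of points of $Y$
\item[ $\Vert \cdot \Vert$ ] the $\ell^1$ norm
\end{description}

\section{Measurable structures} \label{s:meas}

This section collects background material. We fix a countable $\omega$-categorical structure $M$ and put $G=\Aut(M)$.

\subsection{The category $\bS(G)$} \label{ss:SG}

By a \defn{$G$-set} we mean a set with an action of $G$ in which every stabilizer is open. It is \defn{finitary} if there are finitely many orbits. The finitary $G$-sets form the pre-Galois category $\bS(G)$ of \cite{HS}, whose \defn{atoms} are the transitive $G$-sets. This category is closed under finite products and under quotients by invariant equivalence relations.

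If $U$ is an open subgroup then the slice of $\bS(G)$ over $G/U$ is $\bS(U)$. In particular, the $G$-orbits on $X \times G/U$ correspond to the $U$-orbits on $X$, and there are finitely many when $X$ is finitary.

By the Ryll-Nardzewski theorem, every atom is isomorphic to an orbit of $G$ on $M^{\eq}$, and equivariant maps between such orbits are definable. More generally, the subsets of a sort of $M^{\eq}$ that are definable with parameters are those stable under an open subgroup.

An \defn{element} is a point of some $G$-set; in model-theoretic language, this is an imaginary. A finite tuple, set, or multiset of elements is again an element. We say that $b$ is \defn{algebraic} over $a$ if the orbit $G_a b$ is finite. We let $\acl(a)$ be the set of points of $M^{\eq}$ that are algebraic over $a$, and write $b \in \acl(a)$ for any element $b$ algebraic over $a$. A finitary $G$-set contains only finitely many such $b$.

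\subsection{Measures}

For $\omega$-categorical structures, the definition in \cite{MS} takes the following form.

\begin{definition} \label{defn:meas}
The structure $M$ is \defn{measurable} if one can assign to each non-empty definable set $X$ an integer $\dim(X) \ge 0$ and a real number $\mu(X)>0$ such that the following conditions hold:
\begin{enumerate}
\item Both $\dim$ and $\mu$ are invariant under $G$.
\item If $X$ is finite then $\dim(X)=0$ and $\mu(X)=\vert X \vert$.
\item If $X=X_1 \amalg \cdots \amalg X_n$ then $\dim(X)=\max_i \dim(X_i)$, and $\mu(X)$ is the sum of the $\mu(X_i)$ over those $i$ attaining the maximum.
\item If $X \to Y$ is a definable surjection whose fibers all have dimension $d$ and measure $m$ then $\dim(X)=\dim(Y)+d$ and $\mu(X)=m \mu(Y)$.
\end{enumerate}
\end{definition}

\emph{From now on, we assume that $M$ is measurable.} The functions $\dim$ and $\mu$ extend to $M^{\eq}$ with the same properties \cite[\S 5]{MS}. They are therefore defined on non-empty finitary $U$-sets, for every open subgroup $U$. By (b) and (c), the sets of dimension~0 are exactly the finite ones.

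\begin{remark} \label{rmk:open}
An open subgroup $U$ is the automorphism group of an expansion of $M$ by a set definable with parameters. This expansion is $\omega$-categorical and measurable, with the same $\dim$ and $\mu$. Everything we prove about $G$ thus applies to $U$.
\end{remark}

\subsection{Independence} \label{ss:indep}

For elements $a$ and $c$, put $\dim(a/c)=\dim(G_c a)$. Definition~\ref{defn:meas}(d) gives
\begin{displaymath}
\dim(a,b/c)=\dim(a/b,c)+\dim(b/c).
\end{displaymath}
We write $a \perp_c b$ if $\dim(a/b,c)=\dim(a/c)$, and omit $c$ when it is the empty tuple. The above formula shows that this relation is symmetric in $a$ and $b$, and that it is transitive: $a \perp_c (b,b')$ holds if and only if $a \perp_c b$ and $a \perp_{c,b} b'$. By Definition~\ref{defn:meas}(c), any $a$ has a $G_c$-conjugate that is independent from $b$ over $c$.

The next proposition is known (see \cite{EM,Marimon1}), but we include the short proof.

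\begin{proposition} \label{prop:fork}
The type of $a$ over $(b,c)$ divides over $c$ if and only if $\dim(a/b,c)<\dim(a/c)$. Thus $M$ is supersimple of finite $\SU$-rank, and $\perp$ is non-forking independence.
\end{proposition}

\begin{proof}
Put $X=G_c a$ and $X_b=G_{b,c} a$. For a $G_c$-conjugate $b'$ of $b$, let $X_{b'}$ be the corresponding translate of $X_b$. Dividing means that for some $k$ there are arbitrarily long sequences $b_1, \ldots, b_n$ of such conjugates for which no point lies in more than $k$ of the $X_{b_i}$.

If $\dim(X_b)=\dim(X)$ then Definition~\ref{defn:meas}(c) gives $n \mu(X_b) \le k \mu(X)$, and so $n$ is bounded. Now suppose $\dim(X_b)<\dim(X)$, and take the $b_i$ independent over $c$. If $a'$ belongs to $k$ of the $X_{b_i}$ then each of these $b_i$ has smaller dimension over $(a',c)$ than over $c$. The tuple formed by them thus loses at least $k$ dimensions over $a'$, and so $k \le \dim(a'/c)=\dim(X)$.

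The final statement follows since the length of a dividing chain is bounded by the dimension.
\end{proof}

\subsection{Canonical bases}

We need two facts from simplicity theory; see \cite{Wagner} for a general reference. The first is Lascar's equality
\begin{displaymath}
\SU(a,b/c)=\SU(a/b,c)+\SU(b/c),
\end{displaymath}
which holds since the ranks are finite. The second is the following.

\begin{proposition} \label{prop:cb}
Given elements $u$ and $a$, there is an element $b \in \acl(a)$ with $u \perp_b a$, and there are $G_{a,b}$-conjugates $u_1, \ldots, u_n$ of $u$, independent over $a$, such that $b \in \acl(u_1, \ldots, u_n)$.
\end{proposition}

\begin{proof}
Supersimple theories eliminate hyperimaginaries \cite{BPW}, and so the canonical base of the strong type of $u$ over $a$ is a set of imaginaries contained in $\acl(a)$. By supersimplicity, this type does not fork over some finite tuple $b$ from the canonical base. The canonical base is algebraic over any Morley sequence of the type \cite[\S 3.3]{Wagner}, and so $b$ is algebraic over a finite part of one. Since $M$ is $\omega$-saturated, this finite part can be found in $M^{\eq}$.
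\end{proof}

\section{Socles} \label{s:socle}

In this section, we isolate the part of an element in which one can extend independent sets to bases. What we call the socle is the first level in the sense of Buechler \cite{Buechler} and Palac\'in--Wagner \cite{PW}. The results of \S \ref{ss:internal} and \S \ref{ss:socle} are versions of standard facts about levels; we prove them in the form we need.

\subsection{Internal elements} \label{ss:internal}

A \defn{frame} is a pair $(c,x)$, where $c$ is an element and $x$ is a finite tuple of elements, each of which has $\SU$-rank at most one over $c$.

\begin{definition}
An element $b$ is \defn{internal} if there is a frame $(c,x)$ such that $c \perp b$ and $b \in \acl(c,x)$. We then call $(c,x)$ a \defn{frame for $b$}.
\end{definition}

It is clear that conjugates of internal elements are internal, and that an element algebraic over an internal element is internal.

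\begin{proposition} \label{prop:pair}
If $b_1$ and $b_2$ are internal then so is $(b_1,b_2)$.
\end{proposition}

\begin{proof}
Let $(c_i,x_i)$ be a frame for $b_i$. Moving the first frame by $G_{b_1}$, we may assume $c_1 \perp_{b_1} b_2$. Moving the second by $G_{b_2}$, we may assume $c_2 \perp_{b_2} (b_1,c_1)$. Then $c_1 \perp (b_1,b_2)$ and $c_2 \perp (b_1,b_2,c_1)$, and so $c=(c_1,c_2)$ is independent from $(b_1,b_2)$. The entries of $x_1$ and $x_2$ have rank at most one over $c$. Thus $c$ and the concatenation of $x_1$ and $x_2$ form a frame for $(b_1,b_2)$.
\end{proof}

\subsection{The socle} \label{ss:socle}

We now show that each element has a largest internal part.

\begin{proposition} \label{prop:socle}
For each atom $E$ there is a map of atoms $\sigma \colon E \to L$ with the following property: for $e \in E$, the element $\sigma(e)$ is internal, and every internal element algebraic over $e$ is algebraic over $\sigma(e)$.
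\end{proposition}

\begin{proof}
Fix $e \in E$. The elements algebraic over $e$ have dimension at most $\dim(E)$, so we can choose an internal one $b$ of maximal dimension. If $b' \in \acl(e)$ is internal then so is $(b,b')$, and so $b' \in \acl(b)$ by maximality. This applies to each $G_e$-conjugate of $b$. Hence the finite set $G_e b$, regarded as an element, has the same algebraic closure as $b$. It is fixed by $G_e$, so there is an equivariant map $\sigma$ taking $e$ to it.
\end{proof}

We fix such a map for each atom, and call $\sigma(e)$ the \defn{socle} of $e$. The next proposition says that frames interact with an element only through its socle.

\begin{proposition} \label{prop:frame}
If $(c,x)$ is a frame and $c \perp a$ then $(c,x) \perp_{\sigma(a)} a$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:cb} to $u=(c,x)$, and write $u_i=(c_i,x_i)$. The $c_i$ are independent over $a$, and each is independent from $a$. Thus $c'=(c_1, \ldots, c_n)$ is independent from $a$, and hence from $b$. It follows that $c'$ and the concatenation of the $x_i$ form a frame for $b$. Therefore $b$ is internal, and so $b \in \acl(\sigma(a))$. Since $u \perp_b a$, the result follows.
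\end{proof}

\begin{proposition} \label{prop:nonzero}
If $\dim(e)>0$ then $\dim(\sigma(e))>0$.
\end{proposition}

\begin{proof}
Put $s=\SU(e)$, which is positive, and choose $a$ with $\SU(e/a)=s-1$. Apply Proposition~\ref{prop:cb} to $u=e$ to obtain $b$ and $e_1, \ldots, e_n$. Write $e_{<i}$ for $(e_1, \ldots, e_{i-1})$. We have
\begin{displaymath}
s-1=\SU(e_i/e_{<i},a) \le \SU(e_i/e_{<i},b) \le \SU(e_i/b)=s-1.
\end{displaymath}
Put $r_i=\SU(b/e_1, \ldots, e_i)$. Lascar's equality gives
\begin{displaymath}
r_{i-1}-r_i=\SU(e_i/e_{<i})-(s-1) \le 1.
\end{displaymath}
We have $r_0>0$ since $e$ forks with $b$, and $r_n=0$. Let $i$ be minimal with $r_i=0$, and put $c=e_{<i}$. Then $r_{i-1}=1$ and $\SU(e_i/c)=s$. In other words, $(c,b)$ is a frame and $c \perp e_i$.

Now, $b$ is algebraic over $(c,e_i)$ but not over $c$, and so $(c,b)$ is not independent from $e_i$. By Proposition~\ref{prop:frame}, it follows that $\dim(\sigma(e_i))>0$. As $e_i$ is conjugate to $e$, the proof is complete.
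\end{proof}

\subsection{Complements}

We come to the property of socles that drives the main argument.

\begin{proposition} \label{prop:compl}
Let $f \colon E \to A$ be a map of atoms, let $e \in E$, and put $a=f(e)$. Then there are elements $w$ and $y$ such that
\begin{displaymath}
w \perp e, \qquad y \perp a, \qquad \acl(\sigma(e),w)=\acl(\sigma(a),y).
\end{displaymath}
\end{proposition}

\begin{proof}
Let $(c,x)$ be a frame for $\sigma(e)$. Moving it by $G_{\sigma(e)}$, we may assume $c \perp_{\sigma(e)} e$. Then $c \perp e$, and so $c \perp a$. The element $\sigma(a)$ is internal and algebraic over $e$, and is thus algebraic over $\sigma(e)$. Hence both socles belong to $\acl(c,x)$.

Go through the entries of $x$ in order, and keep an entry if it is not algebraic over $c$, $\sigma(a)$, and the entries already kept. Let $x'$ be the resulting tuple, and put $y=(c,x')$. By construction, $\acl(\sigma(a),y)=\acl(c,x)$. A non-algebraic extension of a type of rank one does not fork, and so $x' \perp_c \sigma(a)$. Since $c \perp \sigma(a)$, we find $y \perp \sigma(a)$. Proposition~\ref{prop:frame} gives $y \perp_{\sigma(a)} a$, and so $y \perp a$.

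The same construction, with $e$ in place of $a$, yields $w \perp e$ with $\acl(\sigma(e),w)=\acl(c,x)$.
\end{proof}

\begin{example}
Let $M$ be the free $\bZ/4$-module of countable rank, and let $e$ have order~4. Then we can take $\sigma(e)=2e$. The proposition would be false for the map $e \mapsto a=2e$ if the socles were omitted. Indeed, if $y \perp a$ then $\acl(a,y)$ contains no $e'$ with $2e'=a$.
\end{example}

\section{Random slices} \label{s:laws}

In this section, we use the measure to choose amalgamations at random, and then construct a random parameter over which every infinite atom loses dimension.

\subsection{Laws}

A \defn{law} on a $G$-set $X$ is a discrete probability measure on $X^{\orb}$. Laws can be pushed forward along equivariant maps, and this does not increase $\ell^1$ distances. A $G$-invariant function on $X$ is a random variable with respect to any law. For an orbit $A$, we let $\delta_A$ be the law concentrated at $A$.

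Let $A_1, \ldots, A_n$ be atoms. We define a law $\delta_{A_1} \otimes \cdots \otimes \delta_{A_n}$ on their product by giving an orbit $W$ the mass
\begin{displaymath}
\frac{\mu(W)}{\mu(A_1) \cdots \mu(A_n)}
\end{displaymath}
if $\dim(W)=\sum_i \dim(A_i)$, and mass~0 otherwise. The total mass is~1 by Definition~\ref{defn:meas}(c,d). Note that the orbit of $(a_1,a_2)$ has positive mass exactly when $a_1 \perp a_2$. We extend $\otimes$ to arbitrary laws by multilinearity.

\begin{proposition} \label{prop:tensor}
The operation $\otimes$ is symmetric and associative. It is also natural: if $f \colon X \to X'$ is a map of $G$-sets, and $p$ and $q$ are laws on $X$ and $Y$, then
\begin{displaymath}
(f \times \id)_*(p \otimes q)=(f_*p) \otimes q.
\end{displaymath}
\end{proposition}

\begin{proof}
It is enough to consider laws concentrated on single orbits. Symmetry is clear.

Let $V$ be an orbit on a product $A \times B \times C$ of atoms, with image $W$ in $A \times B$. Then $V$ has full dimension in $A \times B \times C$ if and only if $W$ has full dimension in $A \times B$ and $V$ has full dimension in $W \times C$. In this case, its mass under $(\delta_A \otimes \delta_B) \otimes \delta_C$ is
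\begin{displaymath}
\frac{\mu(W)}{\mu(A)\mu(B)} \cdot \frac{\mu(V)}{\mu(W)\mu(C)} = \frac{\mu(V)}{\mu(A)\mu(B)\mu(C)}.
\end{displaymath}
The same computation applies to any grouping of any number of factors, which proves associativity.

Finally, let $f \colon A \to A'$ be a map of atoms. Its fibers have dimension $\dim(A)-\dim(A')$ and measure $\mu(A)/\mu(A')$, and the same is true for $f \times \id \colon A \times B \to A' \times B$. Thus an orbit $W'$ on $A' \times B$ has full dimension if and only if its inverse image does, and this inverse image has measure $\mu(W')\mu(A)/\mu(A')$. Naturality now follows from Definition~\ref{defn:meas}(c).
\end{proof}

\subsection{Poisson laws}

Let $Y$ be a non-empty finitary $G$-set, and let $q$ be the law giving equal mass to each of its orbits. Consider the $G$-set
\begin{displaymath}
\Sym(Y)=\coprod_{k \ge 0} Y^k/\fS_k
\end{displaymath}
of finite multisets in $Y$. For $t>0$, let $\pi_t$ be the law on $\Sym(Y)$ obtained by pushing forward $\sum_{k \ge 0} e^{-t} \frac{t^k}{k!} q^{\otimes k}$.

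The following proposition shows that adding a point to such a sample is hardly noticeable, even if we prescribe how the point is amalgamated with a given element. The computation is modeled on the Mecke formula for Poisson processes \cite[Chapter~4]{LP}.

\begin{proposition} \label{prop:absorb}
Let $A$ be an atom, let $a_0 \in A$ and $y_0 \in Y$ be independent, and let $W$ be the orbit of $(a_0,y_0)$. Define
\begin{displaymath}
\alpha \colon W \times \Sym(Y) \to A \times \Sym(Y), \qquad \alpha(a,y,s)=(a,s+y),
\end{displaymath}
where $s+y$ is the multiset obtained by adding $y$ to $s$. Then
\begin{displaymath}
\lim_{t \to \infty} \Vert \alpha_*(\delta_W \otimes \pi_t) - \delta_A \otimes \pi_t \Vert = 0.
\end{displaymath}
\end{proposition}

\begin{proof}
Let $p$ be the mass of $W$ under $\delta_A \otimes q$. This is positive since $a_0 \perp y_0$. Let $N(a,s)$ be the number of members $y$ of $s$, counted with multiplicity, for which $(a,y) \in W$.

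Fix $k \ge 1$, and put $\lambda_k=\delta_A \otimes q^{\otimes k}$. Let $I_j$ be the indicator function of the condition $(a,y_j) \in W$ on $A \times Y^k$. By associativity, $\delta_W \otimes q^{\otimes (k-1)}$ has density $I_1/p$ with respect to $\lambda_k$. By symmetry, the measures $I_j \lambda_k$ all have the same push-forward to $A \times Y^k/\fS_k$. Averaging over $j$, we see that the push-forward of $\delta_W \otimes q^{\otimes (k-1)}$ has density $N/(kp)$ with respect to that of $\lambda_k$. The Poisson weight of $k-1$ is $k/t$ times that of $k$. Summing over $k$, we obtain
\begin{equation} \label{eq:density}
\alpha_*(\delta_W \otimes \pi_t) = \frac{N}{pt} \cdot (\delta_A \otimes \pi_t).
\end{equation}

We now compute the first two moments of $N$ under $\delta_A \otimes \pi_t$. Under $\lambda_k$, each $I_j$ has mean $p$. Conditionally on $I_1=1$, the triple $(a,y_1,y_2)$ has law $\delta_W \otimes q$. By naturality, applied to the projection $W \to A$, the pair $(a,y_2)$ then has law $\delta_A \otimes q$. Thus $I_iI_j$ has mean $p^2$ for $i \ne j$. It follows that $N$ has mean $pt$ and $N(N-1)$ has mean $p^2t^2$, and so $N$ has variance $pt$.

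By \eqref{eq:density}, the norm in question is the mean of $\vert N/(pt)-1 \vert$. This is at most $(pt)^{-1/2}$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Lowering the dimension} \label{ss:lower}

Let $\cZ$ be the collection of all subsets of $M^{\eq}$ of the form $\acl(b)$. This is a $G$-set, since $G_b$ stabilizes $z=\acl(b)$. In fact, $G_b$ has finite index in $G_z$, as the points of $G_z b$ are conjugates of $b$ that are algebraic over $b$. Hence
\begin{equation} \label{eq:z}
\dim(e/z)=\dim(e/b)
\end{equation}
for every element $e$.

By a \defn{diagram} we mean a finite collection of atoms together with a finite collection of maps between them. No commutativity is required.

\begin{proposition} \label{prop:lower}
Given a diagram and $\epsilon>0$, one can choose a law $P_E$ on $E \times \cZ$ for each atom $E$ in the diagram such that the following conditions hold:
\begin{enumerate}
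\item If $\dim(E)>0$ and the orbit of $(e,z)$ has positive mass under $P_E$ then $\dim(e/z)<\dim(E)$.
\item For each map $f \colon E \to A$ in the diagram, we have $\Vert (f \times \id)_* P_E-P_A \Vert<\epsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
For each map $f \colon E \to A$ in the diagram, choose $e_f \in E$, put $a_f=f(e_f)$, and let $w_f$ and $y_f$ be the elements provided by Proposition~\ref{prop:compl}. Let $Y$ be a non-empty finitary $G$-set containing all the $w_f$ and $y_f$. For an atom $E$, define $P_E$ to be the push-forward of $\delta_E \otimes \pi_t$ along the map
\begin{displaymath}
E \times \Sym(Y) \to E \times \cZ, \qquad (e,s) \mapsto (e, \acl(\sigma(e),s)).
\end{displaymath}
We show that these laws work when $t$ is large.

(a) For $z=\acl(\sigma(e),s)$, equation \eqref{eq:z} gives
\begin{displaymath}
\dim(e/z) \le \dim(e/\sigma(e))=\dim(E)-\dim(\sigma(e)).
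\end{displaymath}
The claim thus follows from Proposition~\ref{prop:nonzero}.

(b) Fix $f \colon E \to A$. Let $W$, $W'$, and $V$ be the orbits of $(e_f,w_f)$, $(a_f,y_f)$, and $(e_f,w_f,y_f)$. Define laws $Q$ and $Q'$ on $A \times \cZ$ by pushing forward $\delta_W \otimes \pi_t$ and $\delta_{W'} \otimes \pi_t$ along the maps
\begin{displaymath}
(e,w,s) \mapsto (f(e), \acl(\sigma(e),w,s)), \qquad (a,y,s) \mapsto (a, \acl(\sigma(a),y,s)).
\end{displaymath}
We have $\acl(\sigma(e),w,s)=\acl(\sigma(e),s+w)$, and similarly for the second map. Applying Proposition~\ref{prop:absorb} to $W$ and to $W'$, we find
\begin{displaymath}
\Vert Q-(f \times \id)_*P_E \Vert \to 0, \qquad \Vert Q'-P_A \Vert \to 0
\end{displaymath}
as $t \to \infty$.

We claim that $Q=Q'$. The atom $V$ maps to both $W$ and $W'$. By naturality, $Q$ and $Q'$ are therefore push-forwards of the single law $\delta_V \otimes \pi_t$. The two maps $V \times \Sym(Y) \to A \times \cZ$ involved are equal, since $\acl(\sigma(e),w)=\acl(\sigma(f(e)),y)$ for all $(e,w,y) \in V$. This proves the claim.

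As the diagram has only finitely many maps, (b) holds for all sufficiently large $t$.
\end{proof}

\section{Amenability} \label{s:amen}

In this section, we prove Theorem~\ref{mainthm}.

\subsection{Compatible measures}

Let $U$ be an open subgroup of $G$, and consider a diagram of transitive $U$-sets. An \defn{$\epsilon$-compatible system} on this diagram consists of a discrete probability measure $\nu_E$ on each of its sets $E$, such that
\begin{displaymath}
\Vert f_*\nu_E-\nu_A \Vert \le \epsilon
\end{displaymath}
for each of its maps $f \colon E \to A$. We emphasize that $\nu_E$ is a measure on points rather than orbits, and that no invariance is required.

\begin{proposition} \label{prop:compat}
For every open subgroup $U$ and every $\epsilon>0$, every diagram of transitive $U$-sets admits an $\epsilon$-compatible system.
\end{proposition}

\begin{proof}
We proceed by induction on the largest dimension $n$ of a set in the diagram, treating all $U$ and $\epsilon$ at once. If $n=0$ then the sets are finite, and the uniform measures are exactly compatible. Now suppose $n>0$. By Remark~\ref{rmk:open}, we may assume $U=G$. Let $P_E$ be the laws provided by Proposition~\ref{prop:lower}.

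Choose a set $T$ of orbit representatives for $\cZ$. The $G$-orbits on $E \times \cZ$ correspond to pairs $(z,E')$, where $z \in T$ and $E'$ is a $G_z$-orbit on $E$. In these terms, $f \times \id$ takes $(z,E')$ to $(z,f(E'))$. By Proposition~\ref{prop:lower}(a), each $P_E$ is supported on pairs with $\dim(E')<n$.

For $z \in T$, form a diagram of transitive $G_z$-sets as follows. Its sets are the $G_z$-orbits of dimension $<n$ on the sets of the given diagram; there are finitely many of these. Its maps are the restrictions $E' \to f(E')$ of the given maps; note that $\dim(f(E')) \le \dim(E')$. By induction, this diagram has an $\epsilon$-compatible system $\nu_{z,E'}$. We regard $\nu_{z,E'}$ as a measure on $E$, and put
\begin{displaymath}
\nu_E=\sum_{(z,E')} P_E(z,E') \, \nu_{z,E'}.
\end{displaymath}
This is a discrete probability measure on $E$. For a map $f \colon E \to A$ in the diagram, we have
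\begin{align*}
f_*\nu_E-\nu_A
={}& \sum_{(z,E')} P_E(z,E') \big( f_*\nu_{z,E'}-\nu_{z,f(E')} \big) \\
&+ \sum_{(z,A')} \big( (f \times \id)_*P_E-P_A \big)(z,A') \, \nu_{z,A'},
\end{align*}
where both sums run over orbits of dimension $<n$. The first sum has norm at most $\epsilon$ by the choice of the $\nu_{z,E'}$, and the second has norm at most $\epsilon$ by Proposition~\ref{prop:lower}(b). The system is thus $2\epsilon$-compatible. Since $\epsilon$ is arbitrary, the result follows.
\end{proof}

\subsection{Invariant measures}

Proposition~\ref{prop:compat} is a form of Moore's convex Ramsey property, which characterizes amenability \cite{Moore}. We give the direction we need directly.

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Let $G$ act continuously on a non-empty compact Hausdorff space $K$, and fix $x_0 \in K$. Let $F$ be a finite subset of $G$ containing~1, let $\Phi$ be a finite set of continuous functions $K \to [0,1]$, and let $\epsilon>0$. The Radon probability measures on $K$ form a weak-$*$ compact set. It therefore suffices to find such a measure $m$ with
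\begin{equation} \label{eq:almost}
\Big\vert \int \phi(gx) \, dm(x) - \int \phi(x) \, dm(x) \Big\vert \le 4\epsilon
\end{equation}
for all $g \in F$ and $\phi \in \Phi$.

By compactness of $K$, there is an open subgroup $U$ such that $\vert \phi(ux)-\phi(x) \vert \le \epsilon$ for all $u \in U$, $x \in K$, and $\phi \in \Phi$. Put $V=\bigcap_{g \in F} g^{-1}Ug$. Consider the diagram with sets $E=G/V$ and $A=G/U$, and maps
\begin{displaymath}
f_g \colon E \to A, \qquad f_g(hV)=hg^{-1}U,
\end{displaymath}
for $g \in F$. Let $(\nu_E,\nu_A)$ be an $\epsilon$-compatible system. Lift $\nu_E$ to a discrete probability measure on $G$, and let $m$ be the push-forward of this lift along $h \mapsto h^{-1}x_0$.

For $\phi \in \Phi$, define $\overline{\phi} \colon A \to [0,1]$ by choosing a representative $h$ of each coset and putting $\overline{\phi}(hU)=\phi(h^{-1}x_0)$. Then $\overline{\phi}(hU)$ is within $\epsilon$ of $\phi(h^{-1}x_0)$ for every $h \in G$. Since $gh^{-1}=(hg^{-1})^{-1}$, it follows that $\int \phi(gx) \, dm(x)$ is within $\epsilon$ of the integral of $\overline{\phi}$ against $(f_g)_*\nu_E$. It is thus within $2\epsilon$ of $\int \overline{\phi} \, d\nu_A$. This last quantity does not depend on $g$, and so \eqref{eq:almost} holds.
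\end{proof}

\section{Sparse relations} \label{s:sparse}

We now deduce Theorem~\ref{mainthm2} and Corollary~\ref{maincor}.

\subsection{Orientations}

The proof of the next proposition is the orientation argument of \cite{EHN}, written for relations of arbitrary arity.

\begin{proposition} \label{prop:orient}
Let $X$ be a finitary $G$-set and let $R \subset X^r$ be a $G$-stable sparse relation. Then every tuple in $R$ is algebraic over one of its entries.
\end{proposition}

\begin{proof}
Let $c$ be a positive integer witnessing sparseness. An \defn{orientation} of a subset $R' \subset R$ is a function $o \colon R' \to \{1, \ldots, r\}$ such that for each $x \in X$ there are at most $c$ tuples $e \in R'$ with $e_{o(e)}=x$.

Any $n$ tuples in $R$ have at least $n/c$ distinct entries between them. By Hall's marriage theorem, applied with $c$ copies of each point of $X$, every finite subset of $R$ has an orientation. By compactness, so does $R$. The orientations of $R$ thus form a non-empty closed $G$-stable subset $K$ of $\{1, \ldots, r\}^R$. The action of $G$ on $K$ is continuous, and so there is an invariant probability measure $m$ on $K$ by Theorem~\ref{mainthm}.

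Let $e \in R$. There is some $i$ for which the event $o(e)=i$ has probability $p>0$. For each $e'$ in the orbit $G_{e_i} e$, the event $o(e')=i$ also has probability $p$. At most $c$ of these events can occur simultaneously, and so the orbit has at most $c/p$ points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
Suppose $R$ is interpreted in $M$. By Remark~\ref{rmk:open}, we may assume that no parameters are needed, so that $X$ is a finitary $G$-set and $R$ is $G$-stable. Choose $e \in R$ with $\dim(e)=\dim(R)$. By Proposition~\ref{prop:orient}, there is an $i$ such that $\dim(e_i)=\dim(R)$. If $e' \in R$ has $e'_i=e_i$ then
\begin{displaymath}
\dim(e'/e_i)=\dim(e')-\dim(e_i) \le 0.
\end{displaymath}
The fiber of the $i$th projection over $e_i$ is therefore a union of finite $G_{e_i}$-orbits. As there are only finitely many such orbits on $R$, this fiber is finite.
\end{proof}

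\subsection{Hrushovski constructions} \label{ss:hrush}

We briefly recall these structures; see \cite{Hrushovski,Evans1,Wagner} for details. Fix relation symbols $R_1, \ldots, R_k$ and positive weights $\alpha_1, \ldots, \alpha_k$. The \defn{predimension} of a finite structure $A$ is
\begin{displaymath}
\delta(A)=\vert A \vert - \sum_{j=1}^k \alpha_j \vert R_j^A \vert,
\end{displaymath}
where tuples may be counted with or without order. One chooses a suitable unbounded control function $f \ge 0$, and considers the finite structures all of whose substructures $A$ satisfy $\delta(A) \ge f(\vert A \vert)$. The Fra\"iss\'e limit $N$ of this class, taken with respect to closed embeddings, is $\omega$-categorical. We call it an \defn{$\omega$-categorical Hrushovski construction}.

To exclude degenerate cases such as a pure set, we require that some tuple in some $R_j^N$ is not algebraic over any one of its entries. This holds in the usual situation, where points are algebraically closed and some related tuple has two distinct entries.

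\begin{proof}[Proof of Corollary~\ref{maincor}]
Let $R$ be the $\Aut(N)$-orbit of a tuple as in the previous paragraph. It is definable in $N$, and every non-empty fiber of each of its projections is infinite. Since $\delta$ is non-negative on finite substructures of $N$, the relation $R_j^N$ is sparse, and hence so is $R$. By Theorem~\ref{mainthm2}, $R$ is not interpretable in an $\omega$-categorical measurable structure, and so neither is $N$.
\end{proof}

\begin{remark}
Infinite ultraproducts of an asymptotic class of finite structures are measurable, and measurability depends only on the theory \cite{MS,EM}. It follows that no $\omega$-categorical Hrushovski construction is elementarily equivalent to such an ultraproduct.
\end{remark}

\begin{remark}
The only property of the predimension used above is the inequality $\delta \ge 0$. Thus no choice of weights or control function, and no $\omega$-categorical expansion, can turn one of these structures into a counterexample to question (a) of the introduction.
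\end{remark}

\begin{thebibliography}{BPW}

\bibitem[Bue]{Buechler} S.~Buechler. Vaught's conjecture for superstable theories of finite rank. \textit{Ann. Pure Appl. Logic} \textbf{155} (2008).

\bibitem[BPW]{BPW} S.~Buechler, A.~Pillay, F.~O. Wagner. Supersimple theories. \textit{J. Amer. Math. Soc.} \textbf{14} (2001).

\bibitem[CDM]{CDM} Z.~Chatzidakis, L.~van den Dries, A.~Macintyre. Definable sets over finite fields. \textit{J. Reine Angew. Math.} \textbf{427} (1992).

\bibitem[CH]{CH} G.~Cherlin, E.~Hrushovski. \textit{Finite structures with few types}. Annals of Mathematics Studies 152, Princeton University Press, 2003.

\bibitem[EM]{EM} R.~Elwes, D.~Macpherson. A survey of asymptotic classes and measurable structures. In \textit{Model theory with applications to algebra and analysis, Vol.~2}, London Math. Soc. Lecture Note Ser. 350, Cambridge University Press, 2008.

\bibitem[Ev1]{Evans1} D.~M. Evans. $\aleph_0$-categorical structures with a predimension. \textit{Ann. Pure Appl. Logic} \textbf{116} (2002).

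\bibitem[Ev2]{Evans2} D.~M. Evans. Higher amalgamation properties in measured structures. \textit{Model Theory} \textbf{2} (2023).

\bibitem[EHN]{EHN} D.~M. Evans, J.~Hubi\v{c}ka, J.~Ne\v{s}et\v{r}il. Automorphism groups and Ramsey properties of sparse graphs. \textit{Proc. Lond. Math. Soc.} \textbf{119} (2019).

\bibitem[HS]{HS} N.~Harman, A.~Snowden. Pre-Galois categories and Fra\"iss\'e's theorem. arXiv preprint, 2023.

\bibitem[Hru]{Hrushovski} E.~Hrushovski. Simplicity and the Lascar group. Unpublished notes, 1997.

\bibitem[LP]{LP} G.~Last, M.~Penrose. \textit{Lectures on the Poisson process}. Cambridge University Press, 2017.

\bibitem[MS]{MS} D.~Macpherson, C.~Steinhorn. One-dimensional asymptotic classes of finite structures. \textit{Trans. Amer. Math. Soc.} \textbf{360} (2008).

\bibitem[Ma1]{Marimon1} P.~Marimon. On the non-measurability of $\omega$-categorical Hrushovski constructions. arXiv preprint, 2022.

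\bibitem[Ma2]{Marimon2} P.~Marimon. Invariant Keisler measures for $\omega$-categorical structures. arXiv preprint, 2022.

\bibitem[Moo]{Moore} J.~T. Moore. Amenability and Ramsey theory. \textit{Fund. Math.} \textbf{220} (2013).

\bibitem[PW]{PW} D.~Palac\'in, F.~O. Wagner. Ample thoughts. \textit{J. Symb. Log.} \textbf{78} (2013).

\bibitem[Wag]{Wagner} F.~O. Wagner. \textit{Simple theories}. Mathematics and its Applications 503, Kluwer, 2000.

\end{thebibliography}

\end{document}
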